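\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ing}{\mathrm{Ing}}
\newcommand{\G}{\overline{\Gamma}{}^{\,*}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the almost entropic region of four random variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the closure of the set of entropy vectors of $n$ random variables.
For $n\le 3$ it is a polyhedral cone. We prove that for every $n\ge 4$ it is not
semialgebraic, and not even subanalytic.
\end{abstract}

\section{Introduction}

Let $x_1,\ldots,x_n$ be jointly distributed random variables, each taking finitely
many values. Their \emph{entropy vector} is the point
$$
h=\bigl(H(x_i:\ i\in T)\bigr)_{\emptyset\ne T\subset\{1,\ldots,n\}}\in\R^{2^n-1},
$$
where $H$ is the Shannon entropy. All logarithms are in base $2$. The closure $\G_n$ of
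the set of entropy vectors is called the \emph{almost entropic region}. It is a convex
cone (\cite{ZY1}). Its supporting half-spaces are the linear information inequalities, that
is, the linear inequalities that entropy satisfies for every distribution.

A subset of $\R^m$ is \emph{semialgebraic} if it is a finite union of sets, each given by
finitely many polynomial equations and inequalities with real coefficients. Polyhedra are
the simplest examples. Two facts about the shape of $\G_n$ are well known:
\begin{enumerate}
\item[(1)] For $n\le 3$, the cone $\G_n$ is polyhedral. It is cut out by Shannon's
inequalities, which say that conditional entropy and conditional mutual information are
non-negative (\cite{ZY1}).
\item[(2)] For $n\ge 4$, Shannon's inequalities do not suffice (Zhang and Yeung
\cite{ZY2}), and no finite list of linear inequalities does (Mat\'u\v{s} \cite{Ma}).
\end{enumerate}
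This leads to the question: Is $\G_4$ semialgebraic?

\vspace{3mm}

The question was studied by G\'omez, Mej\'{\i}a and Montoya \cite{GMM}, who expected a
negative answer. They proposed to deduce it from a sequence of inequalities of Dougherty,
Freiling and Zeger \cite{DFZ} together with a suitable family of distributions. As far as we
know, no such family had been found, and the question had remained open. The undecidability
theorems of \cite{Li} and \cite{Ya} involve many variables and do not apply to $n=4$.

Let $\one$ be the vector whose coordinates all equal $1$. It is the entropy vector of $n$
copies of the same fair bit. We obtain the following answer.

\vspace{3mm}

\noindent {\bf Theorem:} {\em Let $n\ge 4$. Then $\G_n$ is not semialgebraic. More precisely,
if $U$ is any closed cube centered at $\one$, then $\G_n\cap U$ is neither semialgebraic nor
subanalytic, and it is not definable in any polynomially bounded o-minimal expansion of the
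real field.}

\vspace{3mm}

The proof rests on the idea with which Barbosa and do Carmo \cite{BdC} classified the regular
algebraic surfaces of constant mean curvature in $\R^3$: an algebraic curve that approaches a
line exponentially fast must coincide with it. We attach to $\G_n$ a function $\psi(r)$
that would be semialgebraic if $\G_n$ were. Information inequalities force $\psi$ to decay
exponentially, and explicit distributions show that $\psi$ never vanishes.

\vspace{2mm}

\noindent {\bf Credits.} The plan of playing inequalities with exponential coefficients against
examples is that of \cite{GMM}. Proposition 1 is a version of the inequalities of \cite{DFZ};
see also \cite{CC}. Its basic step goes back to \cite{ZY2} and \cite{MMRV}, and we prove it only
for completeness. The new ingredient is the family of distributions in Proposition 2. It
combines two known devices. One is the use of Behrend's sets \cite{Be} to produce matchings,
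due to Ruzsa and Szemer\'edi \cite{RS}. The other is the covering of a graph that records
modulo $2$ how often each edge is crossed; compare \cite{Ot}.

\section{Preliminaries}

We denote the first four variables by $a,b,c,d$, and we write $ab$ for the pair $(a,b)$, and
so on. Three linear functions of the entropy vector will be used:
\begin{align*}
M&=I(a;b),\\
\eps&=I(a;c|b)+I(b;c|a)+I(a;d|b)+I(b;d|a),\\
\Ing&=I(a;b|c)+I(a;b|d)+I(c;d)-I(a;b).
\end{align*}
The last one is the Ingleton expression. Written out, it is
\begin{equation}\label{ing}
\begin{split}
\Ing={}&H(ab)+H(ac)+H(bc)+H(ad)+H(bd)\\
&-H(a)-H(b)-H(cd)-H(abc)-H(abd).
\end{split}
\end{equation}
A non-strict linear inequality that holds for all entropy vectors holds on $\G_n$, by
continuity. In particular, $M\ge 0$ and $\eps\ge 0$ on $\G_n$.

We begin with the inequalities that produce the exponential decay.

\vspace{3mm}

\noindent {\bf Proposition 1:} {\em For every integer $s\ge 1$, every point of $\G_n$ satisfies}
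\begin{equation}\label{dfz}
-\Ing\ \le\ \frac{M}{2^s-1}+\frac{s-1}{2}\,\eps .
\end{equation}

\vspace{2mm}

\noindent {\bf Proof.} It is enough to consider actual random variables $a,b,c,d$. For a further
variable $z$, put
$$
e(z)=I(a;z|b)+I(b;z|a),
$$
so that $\eps=e(c)+e(d)$. We show first that if $z$ is independent of $cd$ given $ab$, then
\begin{equation}\label{step}
I(a;b|cz)+I(a;b|dz)\ \le\ I(a;b|z)+\Ing+e(z).
\end{equation}
Set $\delta=I(a;b|z)-I(a;b)$. By the chain rule, $\delta=I(a;z|b)-I(a;z)$. Let $w$ be $c$
or $d$. Expanding $I(a;bz|w)$ in two ways gives
$$
I(a;b|wz)-I(a;b|w)=I(a;z|bw)-I(a;z|w).
$$
Since $I(w;z|ab)=0$, we have $I(a;z|bw)\le I(aw;z|b)=I(a;z|b)$. Also,
$I(a;z|w)=I(aw;z)-I(w;z)\ge I(a;z)-I(w;z)$. Therefore
\begin{equation}\label{one}
I(a;b|wz)\ \le\ I(a;b|w)+\delta+I(w;z).
\end{equation}
Next,
$$
I(c;z)+I(d;z)=I(c;d)-I(c;d|z)+I(cd;z)\ \le\ I(c;d)+I(ab;z),
$$
where the conditional independence was used again. Finally, $\delta+I(ab;z)=e(z)$. Adding
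(\ref{one}) for $w=c$ and $w=d$, we see that the left side of (\ref{step}) is at most
$$
I(a;b|c)+I(a;b|d)+I(c;d)+\delta+e(z).
$$
This is the right side of (\ref{step}).

Now take pairs $(c_1,d_1),\ldots,(c_s,d_s)$ that are independent given $ab$, each with the same
conditional distribution as $(c,d)$. For $0\le l\le s$, let $Z_l$ be the collection of the
$2^l$ variables $z=w_1\cdots w_l$ with $w_i\in\{c_i,d_i\}$. The only member of $Z_0$ is a
constant. Put
$$
F_l=\sum_{z\in Z_l}I(a;b|z),
$$
so that $F_0=M$. If $z=w_1\cdots w_l$, then
$$
H(z|ab)=\sum_i H(w_i|ab),\qquad H(z|a)\le\sum_i H(w_i|a),\qquad H(z|b)\le\sum_i H(w_i|b).
$$
Hence $e(z)\le\sum_i e(w_i)$, and so $\sum_{z\in Z_l}e(z)\le l\,2^{l-1}\eps$.

For $l<s$, apply (\ref{step}) to $a,b,c_{l+1},d_{l+1}$ and each $z\in Z_l$. Summing over $z$,
we get
$$
F_{l+1}\ \le\ F_l+2^l\Bigl(\Ing+\frac l2\,\eps\Bigr)\ \le\ F_l+2^l\Bigl(\Ing+\frac{s-1}2\,\eps\Bigr).
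$$
Thus
$$
0\ \le\ F_s\ \le\ M+(2^s-1)\Bigl(\Ing+\frac{s-1}2\,\eps\Bigr),
$$
which is (\ref{dfz}). The proposition follows.

\vspace{3mm}

The distributions will be built from large sets without arithmetic progressions. We call a
subset $S$ of an abelian group \emph{progression-free} if
$$
u,u_1,u_2\in S\ \mbox{ and }\ u_1+u_2=2u\qquad\mbox{imply}\qquad u_1=u_2=u .
$$
We need Behrend's construction in the following form.

\vspace{3mm}

\noindent {\bf Theorem A:} (\cite{Be}.) {\em For every integer $k\ge 1$ there is an abelian group of
order $N=2^{k(k+1)}$ with a progression-free subset $S$ such that}
$$
k\ \le\ \log\frac{N}{|S|}\ \le\ 4k .
$$

\vspace{2mm}

\noindent {\bf Proof.} Let $m=2^k$ and take the group $(\Z/2m\Z)^k$. On the box
$\{0,\ldots,m-1\}^k$ the squared Euclidean norm takes at most $km^2$ values. Let $S$ be a
largest level set, regarded as a subset of the group. Then $m^k/(km^2)\le|S|\le m^k$, so that
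$$
k\ \le\ \log(N/|S|)\ \le\ 3k+\log k\ \le\ 4k .
$$
Suppose that $u_1+u_2=2u$ in the group, with $u,u_1,u_2\in S$. The coordinates of both sides lie
between $0$ and $2m-2$, so the equality holds in $\Z^k$. Then
$|u_1-u_2|^2=2|u_1|^2+2|u_2|^2-4|u|^2=0$. Hence $u_1=u_2=u$.

\section{Proof of the Theorem}

We start with the distributions. They show that $-\Ing$ can be much larger than $\eps$.

\vspace{3mm}

\noindent {\bf Proposition 2:} {\em Let $A$ be an abelian group of order $N$, let $S\subset A$ be a
non-empty progression-free set, and put $\gamma=\log(N/|S|)$. There are random variables
$a,b,c,d$ with
\begin{equation}\label{values}
M=N^2,\qquad \eps=4\gamma,\qquad -\Ing=\log N-3\gamma .
\end{equation}
All coordinates of their entropy vector lie between $N^2-N|S|$ and $N^2+3\log N$.}

\vspace{3mm}

\noindent {\bf Proof.} Choose, independently and uniformly,
\begin{itemize}
\item two elements $\xi,\eta\in A$;
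\item an element $u\in S$;
\item a matrix $K$ with entries in $\Z/2\Z$, whose rows and columns are indexed by $A$.
\end{itemize}
Let $K'$ be obtained from $K$ by changing the single entry in row $\xi$ and column $\eta$. Like
$K$, the matrix $K'$ is uniform and independent of $(\xi,\eta,u)$. Define
$$
a=(\xi,K),\qquad b=(\eta,K').
$$
Let $J$ consist of the row sums of $K'$ and the column sums of $K$, all modulo $2$. The row sums
of $K$ and $K'$ differ exactly in row $\xi$, and their column sums differ exactly in column
$\eta$. Therefore $J$ is a function of $a$, and it is also a function of $b$.

Put $p=\xi+\eta+u$ and $q=\xi+\eta-u$, and consider the sets of positions
$$
P=\{(i,j)\in A\times A:\ p-i-j\in S\},\qquad Q=\{(i,j)\in A\times A:\ i+j-q\in S\}.
$$
The set $P$ depends only on $p$, and $Q$ depends only on $q$. Each has $N|S|$ elements and contains
$(\xi,\eta)$. Define
\begin{align*}
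c&=(p,\ J,\ \mbox{the entries of $K$ outside $P$}),\\
d&=(q,\ J,\ \mbox{the entries of $K$ outside $Q$}).
\end{align*}

The matrices $K$ and $K'$ agree outside $P$. So $c$ is a function of $(a,p)$, and also of $(b,p)$.
In the same way, $d$ is a function of $(a,q)$, and also of $(b,q)$. Write $\sim$ between two
variables when each is a function of the other. Then
\begin{gather*}
ab\sim(\xi,\eta,K),\qquad ac\sim(\xi,p,K),\qquad ad\sim(\xi,q,K),\\
bc\sim(\eta,p,K'),\qquad bd\sim(\eta,q,K').
\end{gather*}
Each of these five triples consists of two uniform elements of $A$ and a uniform matrix, all
three independent. Moreover,
$$
abc\sim abd\sim abcd\sim(\xi,\eta,u,K).
$$

We assert that $cd$ also determines $(\xi,\eta,u,K)$. If $(i,j)\in P\cap Q$, then $u_1=p-i-j$ and
$u_2=i+j-q$ belong to $S$, and $u_1+u_2=p-q=2u$. As $S$ is progression-free, $u_1=u$, that is,
$i+j=\xi+\eta$. Conversely, every position with $i+j=\xi+\eta$ belongs to $P\cap Q$. So
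$$
P\cap Q=\{(i,j):\ i+j=\xi+\eta\}.
$$
This set is known from $p$ and $q$. It gives $\xi+\eta$, and hence $u$. The variables $c$ and $d$
together list all entries of $K$ outside $P\cap Q$, which leaves exactly one unknown entry in each
column. The column sums of $K$ are part of $J$, and they give these entries. Thus $K$ is known.
Comparing the row sums of $K$ with those of $K'$, which are also part of $J$, we find $\xi$,
and then $\eta$. This proves the assertion.

With $\ell=\log N$ and $\sigma=\log|S|=\ell-\gamma$, we have obtained
\begin{gather*}
H(a)=H(b)=N^2+\ell,\\
H(ab)=H(ac)=H(bc)=H(ad)=H(bd)=N^2+2\ell,\\
H(cd)=H(abc)=H(abd)=H(abcd)=N^2+2\ell+\sigma .
\end{gather*}
It follows that $M=N^2$ and that each of the four terms of $\eps$ equals $\ell-\sigma=\gamma$. By
(\ref{ing}),
$$
\Ing=5(N^2+2\ell)-2(N^2+\ell)-3(N^2+2\ell+\sigma)=2\ell-3\sigma=3\gamma-\ell .
$$
This is (\ref{values}).

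Finally, $K$ is independent of $p$ and $q$, so $H(c)\ge H(c|p)\ge N^2-N|S|$, and likewise for
$d$. Every joint entropy is at least the smallest of $H(a),H(b),H(c),H(d)$, and at most
$H(abcd)\le N^2+3\ell$. The proof is complete.

\vspace{3mm}

Now fix $n\ge 4$ and a closed cube $U$ centered at $\one$. For $r\ge 1$, let
$$
C_r=\{h\in\G_n\cap U:\ M(h)\le 1,\ \ -\Ing(h)\ge r\,\eps(h)\},
$$
and define
$$
\psi(r)=\sup\{\eps(h):\ h\in C_r\}.
$$
The set $C_r$ is bounded and contains $\one$, so $\psi(r)$ is a well-defined real number.

Our first claim is that $\psi$ decays exponentially:
\begin{equation}\label{decay}
\psi(r)\ \le\ 4\cdot 2^{-r}\qquad\mbox{for all } r\ge 1 .
\end{equation}
Let $h\in C_r$, and use Proposition 1 with $s$ equal to the integer part of $r$. We get
$$
r\,\eps(h)\ \le\ \frac1{2^s-1}+\frac{r-1}2\,\eps(h).
$$
Since $r-(r-1)/2\ge 1$ and $2^s-1\ge 2^{s-1}\ge 2^{r-2}$, this gives $\eps(h)\le 2^{2-r}$, as
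claimed.

Our second claim is that
\begin{equation}\label{positive}
\psi(r)>0\qquad\mbox{for all } r\ge 1 .
\end{equation}
For each $k$, apply Proposition 2 to the group and the set given by Theorem A. If $n>4$, let the
remaining variables be equal to $a$. Denote by $h_k$ the resulting entropy vector divided by
$N^2$. Since $\G_n$ is a cone, $h_k\in\G_n$. We have $k\le\gamma\le 4k$ and $\log N=k(k+1)$. So
(\ref{values}) gives $M(h_k)=1$, $\eps(h_k)>0$ and
\begin{equation}\label{ratio}
\frac{-\Ing(h_k)}{\eps(h_k)}=\frac{\log N}{4\gamma}-\frac34\ \ge\ \frac{k-11}{16}.
\end{equation}
All coordinates of $h_k$ lie between $1-2^{-k}$ and $1+3N^{-2}\log N$, so $h_k\to\one$.
Therefore $h_k\in C_r$ for all large $k$, and (\ref{positive}) follows.

Suppose now that $\G_n\cap U$ is semialgebraic. By the Tarski--Seidenberg theorem, $\psi$ is
then a semialgebraic function. Hence its graph lies on an algebraic curve: there is a non-zero
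polynomial $F$ with
$$
F(r,\psi(r))=0\qquad\mbox{for all } r\ge 1
$$
(see \cite{BCR}, Chapter 2, for both facts). Write
$$
F(r,z)=f_0(r)+f_1(r)z+\cdots+f_j(r)z^j .
$$
Because of (\ref{positive}), we may divide $F$ by a power of $z$ and assume that the polynomial
$f_0$ is not zero. On the other hand, by (\ref{decay}),
$$
f_0(r)=-\sum_{i\ge 1}f_i(r)\,\psi(r)^i\ \longrightarrow\ 0\qquad\mbox{as } r\to\infty .
$$
A polynomial that tends to $0$ at infinity is zero, and we have a contradiction. So $\G_n\cap U$
is not semialgebraic, and neither is $\G_n$.

More generally, suppose that $\G_n\cap U$ is definable in a polynomially bounded o-minimal
expansion of the real field. Then $1/\psi$ is definable too. By the definition of polynomial
boundedness, $1/\psi(r)\le r^j$ for some $j$ and all large $r$, which contradicts (\ref{decay}).
Compact subanalytic sets are definable in such a structure (van den Dries \cite{vdD}), so
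$\G_n\cap U$ is not subanalytic. The Theorem is proved.

\vspace{3mm}

\noindent {\bf Remark:} Inequality (\ref{ratio}) alone, together with Proposition 1, would be
compatible with a semialgebraic cone if the term $M/(2^s-1)$ in (\ref{dfz}) were replaced by
$M/s$. For example, a boundary curve $-\Ing=\sqrt{M\eps}$ allows $-\Ing/\eps$ to be unbounded.
It is the exponential rate in (\ref{dfz}) that excludes every power law.

\section{Final Remarks}

{\bf The shape of the boundary.} The preceding arguments also measure how far $\G_4$ is from
having a flat face at $\eps=0$. For $0<t\le 1$, let
$$
\varphi(t)=\sup\{-\Ing(h):\ h\in\G_4,\ M(h)\le 1,\ \eps(h)\le t\}.
$$

\vspace{2mm}

\noindent {\bf Proposition 3:} {\em For $0<t\le 1$,}
$$
\frac1{23}\sqrt{\log\frac1t}-1\ \le\ \frac{\varphi(t)}{t}\ \le\ \frac12\log\frac1t+\frac32 .
$$

\vspace{2mm}

\noindent {\bf Proof.} Put $L=\log(1/t)$. For the upper bound, take $s=\lceil L\rceil+1$ in
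Proposition 1. Then $2^s-1\ge 1/t$ and $s-1\le L+1$, so $\varphi(t)\le t+(L+1)t/2$.

Since $\varphi\ge 0$, the lower bound needs proof only when $L>23^2$. Let $k$ be the largest integer
with $2k(k+1)\le L$. Then $k>\sqrt{L/2}-2$. The entropy vector given by Theorem A and
Proposition 2 has
$$
M=2^{2k(k+1)}\le\frac1t,\qquad \eps\le 16k,\qquad -\Ing\ge k(k-11).
$$
Multiplying it by $t/(16k)$, we obtain a point of $\G_4$ with $M\le 1$ and $\eps\le t$. Hence
$$
\frac{\varphi(t)}t\ \ge\ \frac{k-11}{16}\ \ge\ \frac{\sqrt{L/2}-13}{16}\ \ge\ \frac{\sqrt L}{23}-1 .
$$

\vspace{2mm}

\noindent {\bf Information inequalities.} Letting $s\to\infty$ in Proposition 1, we see that on $\G_4$
$$
I(a;c|b)=I(b;c|a)=I(a;d|b)=I(b;d|a)=0\qquad\mbox{implies}\qquad \Ing\ge 0 .
$$
By (\ref{ratio}), there is no constant $\lambda$ such that $\Ing+\lambda\eps\ge 0$ for all
distributions. So this implication is \emph{essentially conditional} in the sense of Kaced and
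Romashchenko \cite{KR}.

The dual of a semialgebraic cone is semialgebraic, and the closed convex cone $\G_n$ is the dual
of the cone of all linear information inequalities. Projections of semialgebraic sets are
semialgebraic as well. The Theorem therefore has the following consequence.

\vspace{3mm}

\noindent {\bf Corollary.} {\em For $n\ge 4$, the cone of linear information inequalities in $n$
variables is not semialgebraic. Neither this cone nor $\G_n$ is the projection of the feasible
set of a semidefinite program.}

\vspace{3mm}

Proposition 3 leaves the exact order of $\varphi(t)/t$ undetermined between $\sqrt{\log(1/t)}$ and
$\log(1/t)$. The square root comes from the density of Behrend's sets. Our argument also does not
decide whether $\G_4$ is definable in the real field with the exponential function, which is
o-minimal but not polynomially bounded.

\end{document}
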